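\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Lossless Strichartz estimates and rough potentials]{Lossless Strichartz estimates and the Schr\"odinger equation with rough potential: high-dimensional periodic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We consider the Schr\"odinger equation
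\[
i\partial_tu+\Delta u+\eta u=0
\]
on the torus $\T^d$, $d\ge2$, with an unbounded potential $\eta$. Such a potential tolerates no loss of derivatives in the linear estimates. We prove that $\ell^2$ decoupling for the paraboloid and the sphere in $\R^n$ holds with a constant independent of the scale when $2\le p<\frac{2n}{n-1}$. Hence the $L^p$ Strichartz estimate on $\T^d$ holds without loss for $p<\frac{2(d+1)}d$, and normalized toral eigenfunctions are uniformly bounded in $L^p$ for $p<\frac{2d}{d-1}$. This proves two conjectures of Bourgain in a nontrivial range of exponents in every dimension. We deduce that the equation is globally well-posed in $H^s(\T^d)$, in the sharp range $0\le s\le2$, for every complex $\eta\in L^r(\T^d)$ with $r>d$. For real $\eta$ in this class we also prove observability from every space-time set of positive measure, which had been conjectured for bounded potentials. The proof combines a heat flow for vector fields, an induction on the dimension of transversal configurations, and a decomposition of frequency space adapted to the mass of the solution.
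\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the linear Schr\"odinger equation
\begin{equation}\label{eq}
\left\{\aligned
&i\partial_tu(t,x)+\Delta u(t,x)+\eta(x)u(t,x)=0,\\
&u(0,x)=u_0(x),
\endaligned\right.
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, where the complex-valued potential $\eta$ is only assumed to lie in $L^r(\T^d)$.

The Sobolev regularity that survives a rough potential was determined on $\T$ by Mauser, Wu and Zhao \cite{MWZ}, and on $\R$ and $\R^d$ by Bai, Lian and Wu \cite{BLW1,BLW2}. In particular, by \cite{BLW2}, the problem is well-posed in $H^2(\R^d)$ when $r\ge\frac d2$ and $r>2$. That result starts from well-posedness in $L^2$. Since a complex potential does not conserve the mass, this first step depends on the Strichartz estimates.

On a torus of high dimension, the first step meets an old problem of harmonic analysis. Let $\Pi_n$ be the projection onto $\ker(\Delta+n)$. The first Picard iterate of \eqref{eq} at time $2\pi$ is
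\[
i\int_0^{2\pi}e^{-it\Delta}\eta\, e^{it\Delta}dt=2\pi i\sum_n\Pi_n\eta\Pi_n .
\]
This operator commutes with $\Delta$, so it has the same norm on every $H^s$. By duality, that norm is at most $C\|\eta\|_{L^r}$ for all $\eta$ if and only if
\begin{equation}\label{eig}
\|\Pi_nf\|_{L^p(\T^d)}\le C\|f\|_{L^2(\T^d)}\quad\mbox{uniformly in }n,
\end{equation}
where $p=\frac{2r}{r-1}$. Thus a factor $n^\ep$ in \eqref{eig} cannot be compensated by smoother data. Two critical indices appear.

{\bf Critical index for the eigenfunctions}. Bourgain \cite{B93b,B13} conjectured \eqref{eig} for $p<\frac{2d}{d-2}$. This corresponds to $r>\frac d2$, the range of subcritical potentials in \cite{BLW2}.

{\bf Critical index for the evolution}. For potentials depending on time, \eqref{eig} is replaced by the lossless Strichartz estimate
\begin{equation}\label{str}
\|e^{it\Delta}f\|_{L^p([0,1]\times\T^d)}\le C\|f\|_{L^2(\T^d)},
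\end{equation}
which Bourgain \cite{B93a} conjectured for $p<\frac{2(d+2)}d$.

Let us recall what is known. Zygmund \cite{Z} proved \eqref{str} for $d=1$ and \eqref{eig} for $d=2$, both with $p=4$. With a loss of $\ep$ derivatives, Bourgain \cite{B13} proved \eqref{str} for $p\le\frac{2(d+1)}d$ and \eqref{eig} for $p\le\frac{2d}{d-1}$. The decoupling theorem of Bourgain and Demeter \cite{BD} extended these ranges to $p\le\frac{2(d+2)}d$ and $p\le\frac{2(d+1)}{d-1}$, with the same loss. Killip and Visan \cite{KV} removed the $\ep$ from the scale-invariant Strichartz estimates above the critical index. Herr and Kwak \cite{HK} found the exact logarithmic loss at the critical index on $\T^2$. To our knowledge, \eqref{str} was not known for any $p>2$ when $d\ge2$, and \eqref{eig} was not known for any $p>2$ when $d\ge3$.

\subsection{Main results}
Our first theorem is a decoupling inequality without loss. For $m\in d^{-1}\Z^d$ let
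\[
\Theta_m=\big\{(\tau,\xi)\in\R\times\R^d:\ |\xi-m|\le\tfrac12,\ \big|\tau+|\xi|^2\big|\le1\big\}.
\]

\begin{thm}\label{T1}
Let $d\ge2$, and let $(u_m)$ be any finite family in $L^p(\R^{1+d})$ with $\widehat{u_m}$ supported in $\Theta_m$. Then
\begin{equation}\label{dec}
\Big\|\sum_mu_m\Big\|_{L^p}\le C(d,p)\Big(\sum_m\|u_m\|_{L^p}^2\Big)^{\frac12}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(i)] $2\le p<\frac{2(d+1)}d$;
\item[(ii)] $2\le p<\frac{2d}{d-1}$, and there is $R\ge0$ such that $|\tau+R^2|\le1$ on the support of every $\widehat{u_m}$.
\end{enumerate}
\end{thm}

After rescaling, (i) is $\ell^2$ decoupling for the paraboloid in $\R^{d+1}$ and (ii) is $\ell^2$ decoupling for the sphere in $\R^d$, with constants independent of the scale.

\begin{thm}\label{T2}
Let $d\ge2$. Then \eqref{str} holds for $2\le p<\frac{2(d+1)}d$, and \eqref{eig} holds for $2\le p<\frac{2d}{d-1}$. The same is true on every flat torus, with $\Pi_n$ the spectral projection of $-\Delta$ onto $[n,n+1)$.
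\end{thm}

We return to \eqref{eq}. Global well-posedness in $H^s$ means that every $u_0\in H^s$ gives a solution in $C(\R;H^s)$, unique in an auxiliary space and continuous in $u_0$.

\begin{thm}\label{T3}
Let $d\ge2$, $d<r\le\infty$ and $\eta\in L^r(\T^d;\mathbb C)$. Then \eqref{eq} is globally well-posed in $H^s(\T^d)$ for $0\le s\le2$. There is a real bounded $\eta$ for which it is ill-posed in $H^s(\T^d)$ for every $s>2$.
\end{thm}

The table describes the situation for $d\ge3$.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}
\hline
 & known before & this paper & expected\\ \hline
Strichartz estimate \eqref{str} & $p=2$ & $p<\frac{2(d+1)}d$ & $p<\frac{2(d+2)}d$\\ \hline
eigenfunction estimate \eqref{eig} & $p=2$ & $p<\frac{2d}{d-1}$ & $p<\frac{2d}{d-2}$\\ \hline
all complex $\eta\in L^r$ & $r=\infty$ & $r>d$ & $r>\frac d2$\\ \hline
\end{tabular}
\end{center}

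\begin{remark}
We do not reach the full conjectured ranges. Our exponents are those of the multilinear restriction estimate, as in \cite{B13}, without the endpoints.
\end{remark}

\subsection{A discussion on observability}
It has been conjectured that the Schr\"odinger flow on $\T^d$ with a bounded real potential is observable from every set of positive measure; see \cite{BBZ,BZhu}. Anantharaman and Maci\`a \cite{AM} treated open sets and bounded potentials that are continuous almost everywhere. On $\T^2$, rough potentials were treated by Bourgain, Burq and Zworski \cite{BBZ} and rough spatial sets by Burq and Zworski \cite{BZ}, using Zygmund's inequality. Burq and Zhu \cite{BZhu} reduced the conjecture to integrability bounds for free solutions. Theorem \ref{T2} provides such bounds, and the conjecture follows.

\begin{thm}\label{T4}
Let $d\ge2$, $r>d$, and let $\eta\in L^r(\T^d)$ be real. For every measurable $\Omega\subset\R\times\T^d$ of positive measure there is $C$ such that all solutions of \eqref{eq} satisfy
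\[
\|u_0\|_{L^2}^2\le C\int_\Omega|u(t,x)|^2dtdx .
\]
\end{thm}

\subsection{Difficulty, novelty, ideas of proof}
The argument of \cite{B13} uses the method of Bourgain and Guth \cite{BG}. It loses a factor in the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}, and a constant at each step of an induction on scales. We avoid that induction. If $D$ is the best constant for frequencies of size at most $N$, we show that $D\to\infty$ would imply $D=o(D)$.

$\bullet$ \textit{A transported density.} Suppose that the spectrum of $u$ is near a piece of a quadric. We dominate $|u|^2$ by a density of comparable mass whose current lies in a narrow cone at every point. A heat flow then gives a multilinear estimate without loss. It needs no bound on the curvature, so it is uniform under anisotropic rescaling.

$\bullet$ \textit{Induction on frames.} A $k$-frame consists of $k+1$ waves with frequencies near the vertices of a $k$-simplex of arbitrary shape. We prove that the waves of a frame have overlap $o(D)$, by descending induction on $k$. The case $k=d$ is the multilinear estimate, and the case $k=0$ is the theorem. The statement for $k+1$ forces the significant frequencies at each point to lie near a $k$-plane.

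$\bullet$ \textit{Decomposition by mass.} We locate this plane only up to the precision at which its neighborhood carries little mass. The scales involved may be arbitrarily far apart, but their number is bounded independently of $N$. A maximal estimate shows that all neighborhoods of small mass together contribute a small fraction of $D$.

\subsection{Organization of the paper}
Section 2 contains notation and two combinatorial lemmas. The multilinear estimate is proved in Section 3. Section 4 treats frames and sets of small mass. Theorem \ref{T1} is proved in Section 5, Theorems \ref{T2} and \ref{T3} in Section 6, and Theorem \ref{T4} in Section 7.

\section{Preliminary}

\subsection{Notations}
We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. The \emph{spectrum} of a function is the support of its Fourier transform, and $\mathrm{Op}(a)$ is the Fourier multiplier with symbol $a$. We write $z=(t,x)$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $|a|_1=\sum|a_j|$. The standard basis vectors are $e_i$. In Sections 3--5, functions may take values in a Hilbert space, whose norm is $|\cdot|$.

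\subsection{Basic lemmas}
The first lemma is the net theorem of Haussler and Welzl, for a family of finite Vapnik--Chervonenkis dimension.

\begin{lem}[See \cite{HW}]\label{net}
Given $n,b$ and $\gamma>0$, there is $K$ with the following property. For every finitely supported measure $\lambda$ on $\R^n$ of mass at most $1$, there is a set $X$ of at most $K$ points of its support which meets every set of measure larger than $\gamma$ defined by at most $b$ polynomial inequalities of degree at most $2$.
\end{lem}

We call $X$ a $\gamma$-net. The next lemma is a weak form of the partition theorems of computational geometry; compare \cite{Ma}. The \emph{cells} of a finite family of affine hyperplanes are the components of the complement of their union.

\begin{lem}\label{cells}
Let $n\ge1$, $\gamma>0$, and let $\lambda$ be as above. There is a family of at most $C(n,\gamma)$ hyperplanes such that the cells meeting any given hyperplane have total measure at most $\gamma$.
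\end{lem}

\begin{proof}
Take a $\gamma(n+1)^{-2}$-net $X$ for $b=2$, and add an affine basis of $\R^n$ to it. We use all hyperplanes spanned by points of $X$. Let $f$ be a nonconstant affine function. Consider the affine functions $g$ with $g\ge0$ on $X\cap\{f\ge0\}$ and $g\le0$ on $X\cap\{f\le0\}$. They form a pointed polyhedral cone containing $f$, and the elements of its extreme rays vanish on hyperplanes of our family. By Carath\'eodory's theorem, $f$ is a sum of at most $n+1$ such elements $g_i$.

Each $g_i$ has a constant nonzero sign on a cell. So a cell meeting $\{f=0\}$ lies in one of the sets $\{g_i>0>g_j\}$. These sets miss $X$, and hence each has measure at most $\gamma(n+1)^{-2}$.
\end{proof}

\section{A multilinear estimate without loss}

We begin with a perturbation of the Loomis--Whitney inequality. The heat flow method is that of \cite{BCT,BB}. Related inequalities for Lipschitz tubes and for divergence-free tensors are in \cite{G,S}. In this section
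\[
n\ge1,\qquad q>1,\qquad (n-1)q<n .
\]

\begin{lem}\label{heat}
There is $\ep=\ep(n,q)>0$ with the following property. For $1\le i\le n$, let $\rho_i\ge0$ be a function and $J_i$ a vector field on $\R^n$, both smooth, bounded and integrable, with
\begin{equation}\label{cone}
|J_i-\rho_ie_i|\le\ep\rho_i,\qquad|\dv J_i|\le C_0\rho_i .
\end{equation}
Then $\int\prod_i\rho_i^{q/n}\le C(n,q,C_0)\prod_i\|\rho_i\|_1^{q/n}$.
\end{lem}

\begin{proof}
We may assume that no $\rho_i$ vanishes identically. Replace $\rho_i,J_i$ by $e^{s\Delta}\rho_i,e^{s\Delta}J_i$, $0<s\le1$. This preserves \eqref{cone}. Put $a=q/n$ and
\[
b_i=\frac{J_i}{\rho_i}-e_i,\qquad\beta_i=\rho_i\Big(1-\frac{|b_i|^2}\ep\Big),\qquad Y_i=\nabla\log\beta_i,\qquad F=\prod_i\beta_i^a .
\]
Since $|b_i|\le\ep\le\frac12$, we have $\frac12\rho_i\le\beta_i\le\rho_i$ and $|Y_i-\nabla\log\rho_i|\le4|\nabla b_i|$. Both $\rho_i$ and $\rho_ib_i$ solve the heat equation, so $(\partial_s-\Delta)\beta_i=2\ep^{-1}\rho_i|\nabla b_i|^2$. With $Y^2=\sum|Y_i|^2$ and $Z^2=\sum|\nabla b_i|^2$, it follows that
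\begin{equation}\label{super}
(\partial_s-\Delta)F\ge aF\Big(\frac2\ep Z^2+Y^2-a\Big|\sum_iY_i\Big|^2\Big).
\end{equation}
The identity $(e_i+b_i)\cdot\nabla\log\rho_i=\rho_i^{-1}\dv J_i-\dv b_i$ gives
\[
|e_i\cdot Y_i|\le\ep|Y_i|+C_n|\nabla b_i|+C_0 .
\]
Apply the Cauchy--Schwarz inequality to the other $n-1$ terms in each component of $\sum Y_i$. We get
\[
\Big|\sum_iY_i\Big|\le(\sqrt{n-1}+\ep)Y+C_n(Z+C_0).
\]
As $a(n-1)<1$, for all small $\ep$ we have $a|\sum Y_i|^2\le Y^2+C_1(Z^2+C_0^2)$, with $C_1=C_1(n,q)$. If also $\ep\le2/C_1$, then \eqref{super} gives $(\partial_s-\Delta)F\ge-CF$. By the maximum principle,
\[
\int F(s)\le e^C\int F(1)\lesssim\prod_i\|e^\Delta\rho_i\|_q^a\lesssim\prod_i\|\rho_i\|_1^a .
\]
Let $s\to0$ and use Fatou's lemma.
\end{proof}

\begin{prop}\label{multi}
There is $\ep=\ep(n,q)>0$ with the following property. Let $Q$ be a real polynomial of degree at most $2$ on $\R^n$. Let $U_1,\dots,U_n\in L^2(\R^n)$ have compact spectra, and assume that $|Q|\le C_0$ and $|\nabla Q-e_i|\le\ep$ on the spectrum of $U_i$. Then
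\[
\int_{\R^n}\prod_i|U_i|^{2q/n}\le C(n,q,C_0)\prod_i\|U_i\|_2^{2q/n}.
\]
\end{prop}

\begin{proof}
Fix $i$. The symbols $a_0=Q/C_0$ and $a_j=(\partial_jQ-\delta_{ij})/\ep$, $1\le j\le n$, are bounded by $1$ on the spectrum of $U_i$. Define the Hilbert space valued function
\[
V=\big(2^{-|\alpha|}\mathrm{Op}(a^\alpha)U_i\big)_{\alpha\in\N_0^{n+1}} .
\]
Then $|U_i|\le|V|$ and $\|V\|_2\lesssim\|U_i\|_2$. Shifting the index $\alpha$ gives the pointwise inequality
\begin{equation}\label{shift}
|\mathrm{Op}(a_j)V|\le2|V|,\qquad0\le j\le n .
\end{equation}
Set $\rho_i=|V|^2$ and $J_i=\mathrm{Re}\langle\mathrm{Op}(\nabla Q)V,V\rangle$. Since $Q$ is quadratic,
\[
Q(\zeta)-Q(\zeta')=\tfrac12(\zeta-\zeta')\cdot\big(\nabla Q(\zeta)+\nabla Q(\zeta')\big),
\]
and therefore $\dv J_i=-2\,\mathrm{Im}\langle\mathrm{Op}(Q)V,V\rangle$. By \eqref{shift}, $|J_i-\rho_ie_i|\le2\sqrt n\,\ep\rho_i$ and $|\dv J_i|\le4C_0\rho_i$. Now apply Lemma \ref{heat}.
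\end{proof}

\section{Frames and sets of small mass}

In Sections 4 and 5 we fix $p>2$ as in one of the two cases of Theorem \ref{T1}. The case $p=2$ is Plancherel's theorem. Put $q=p/2$, and fix $q_1>q$ such that $2q_1$ is still in the permitted range.

\subsection{Waves}
A \emph{wave} is a finite family $(u_m)$ of Hilbert space valued functions as in Theorem \ref{T1}. We write $u$ both for the family and for its sum. In case (ii), waves that occur together have the same $R$. The \emph{labels} of $u$ are the $m$ with $u_m\ne0$. For $S\subset\R^d$ let
\[
u_S=\sum_{m\in S}u_m,\qquad\mu_u(S)=\sum_{m\in S}\|u_m\|_p^2 .
\]
We call $\mu_u(\R^d)$ the \emph{mass} of $u$. All labels will lie in $\{|m|\le N\}$. Let $D=D(N)<\infty$ be the best constant in
\[
\big\||u|^2\big\|_q\le D\mu_u(\R^d)
\]
over all such waves, and over all $R$ in case (ii). We must prove that $D$ is bounded.

We shall use repeatedly that \emph{an averaged density is again the density of a wave}. Indeed, let $\kappa$ be a probability density on $\R^{1+d}$, and put $\tilde u_m(z)=u_m(z-\cdot)\in L^2(\kappa)$. Then $\tilde u$ is a wave with the same labels, $\mu_{\tilde u}\le\mu_u$, and $|\tilde u|^2=\kappa*|u|^2$.

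Let $\K\subset\R^{1+d}$ be a symmetric convex body containing $\{0\}\times\{|x|\le1\}$, and let $\|\cdot\|_\K$ be its norm. For $w\ge1$, let $\kappa_w$ be the probability density proportional to $(1+w\|z\|_\K)^{-d-2}$. The operator $Mf=\sup_w\kappa_w*|f|$ is bounded on $L^q$ uniformly in $\K$, by the Hardy--Littlewood theorem.

Fix a nonzero $\varphi\in C_c^\infty(\{|\xi|<\frac12\})$. For $\sigma\in\R^d$ define
\[
h_w[u](\sigma)=w^{-d}\kappa_w*\Big|\mathrm{Op}\Big(\varphi\Big(\frac{\xi-\sigma}w\Big)\Big)u\Big|^2 .
\]
This is a function of $z$. It involves only the labels with $|m-\sigma|\le w$, and its square root is a seminorm in $u$. By Plancherel's theorem in $\sigma$, the integral $\int h_w[u]d\sigma$ is a constant multiple of the convolution in $x$ of $\kappa_w*|u|^2$ with $w^d|\check\varphi(wx)|^2$. Hence
\begin{equation}\label{hus}
\int h_w[u](\sigma)d\sigma\sim\kappa_w*|u|^2\le M|u|^2 .
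\end{equation}
If $I$ runs over a partition of $\R^d$ into cubes of side $w$, only $O(1)$ cubes contribute for each $\sigma$. Thus
\begin{equation}\label{orth}
\kappa_w*|u|^2\lesssim\sum_I\kappa_w*|u_I|^2\lesssim w^d\sum_m\kappa_w*|u_m|^2 .
\end{equation}

\subsection{Frames}
\begin{definition}
Let $0\le k\le d$. Waves $u^0,\dots,u^k$ of mass at most $1$ form a $k$-frame with aperture $c$, thickness $w$, vertices $v_0,\dots,v_k\in\R^d$ and width $\delta$ if $1\le w\le c\delta$,
\begin{equation}\label{width}
\Big|\sum_ja_jv_j\Big|\ge\delta|a|_1\quad\mbox{whenever }\sum_ja_j=0,
\end{equation}
and every label of $u^i$ can be written as $\sum\theta_jv_j+y$ with $\sum\theta_j=1$, $|\theta-e_i|_1\le c$ and $|y|\le w$.
\end{definition}

Given a frame, let $E$ be the orthogonal complement of the vectors $v_j-v_0$. Every $\xi\in\R^d$ has a unique decomposition
\[
\xi=\sum_j\theta_j(\xi)v_j+\nu(\xi),\qquad\sum_j\theta_j(\xi)=1,\qquad\nu(\xi)\in E .
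\]
By \eqref{width}, $\theta$ is $\delta^{-1}$-Lipschitz for the norm $|\cdot|_1$. So the labels of $u^i$ satisfy
\begin{equation}\label{lab}
|\theta(m)-e_i|_1\le2c,\qquad|\nu(m)|\le w .
\end{equation}
We associate with the frame the body
\[
\K=\Big\{\delta^{-1}\sum_js_j(1,2v_j)+(0,y):\ |s|_1\le1,\ y\in\R^d,\ |y|\le1\Big\}.
\]
By \eqref{width}, requiring $y\in E$ changes $\K$ by at most a bounded dilation.

\begin{lem}[Local estimate]\label{local}
Let $k\le d$ in case (i) and $k\le d-1$ in case (ii). There is $c_*>0$ such that, for every $k$-frame of aperture $c\le c_*$ and thickness $w$, the functions
\[
F=\prod_i|u^i|^{\frac2{k+1}},\qquad F^*=\prod_i\big(\kappa_w*|u^i|^2\big)^{\frac1{k+1}}
\]
satisfy
\begin{equation}\label{loc}
\frac1{|w^{-1}\K|}\int_{z+w^{-1}\K}F^{q_1}\lesssim F^*(z)^{q_1}\quad\mbox{for all }z .
\end{equation}
In particular, $\|F\|_q\lesssim\|F^*\|_q\lesssim w^d$.
\end{lem}

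\begin{proof}
Parametrize space-time by $z+w^{-1}\big(\delta^{-1}\sum s_j(1,2v_j)+(0,y)\big)$, with $s\in\R^{k+1}$ and $y\in E$. The variable dual to $s_j$ is $\zeta_j=(\tau+2v_j\cdot\xi)/(\delta w)$. Let
\[
Q=\frac{\tau+|\xi|^2-|\nu(\xi)|^2}{\delta w}.
\]
Then $dQ=\sum_j\theta_j(\xi)d\zeta_j$. So $Q$ is a polynomial in $\zeta$ alone, and $\nabla_\zeta Q=\theta$. Suppose that an increment $\dot\zeta$ of $\zeta$ changes $\theta$ by $a$. Since $\sum a_j=0$,
\begin{equation}\label{hess}
\delta^2|a|_1^2\le\Big|\sum_ja_jv_j\Big|^2=\frac{\delta w}2\sum_ja_j\dot\zeta_j .
\end{equation}
Thus the Hessian of $Q$ is $O(w/\delta)=O(c)$. Together with \eqref{lab}, this gives $|Q|\lesssim1$ and $|\nabla Q-e_i|\lesssim c$ on the unit neighborhood of the $\zeta$-spectrum of $u^i$. The spectrum of $u^i$ in the variable dual to $y$ has diameter $O(1)$.

Take a Schwartz function $\phi(s,y)$ with spectrum in the unit ball and $|\phi|\ge1$ on $z+w^{-1}\K$. Apply Proposition \ref{multi}, with $n=k+1$ and exponent $q_1$, to the functions $(\phi u^i)(\cdot,y)$. By Bernstein's inequality in $y$,
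\[
\sup_y\|\phi u^i\|_{L^2_s}^2\lesssim\|\phi u^i\|_{L^2_{s,y}}^2\lesssim\kappa_w*|u^i|^2(z).
\]
Integration over $|y|\lesssim1$ proves \eqref{loc}. The last assertion follows from H\"older's inequality, integration in $z$, and \eqref{orth}.
\end{proof}

\begin{lem}\label{top}
Every $d$-frame of sufficiently small aperture satisfies $\big\|\min_i|u^i|^2\big\|_q\lesssim1$.
\end{lem}

\begin{proof}
Here $E=\{0\}$. By \eqref{lab}, the frame has aperture $2c$ and thickness $1$. In case (i), Lemma \ref{local} concludes.

In case (ii) we repeat its proof at a fixed time. Write $0=\sum_{j=0}^d\alpha_jv_j$ with $\sum\alpha_j=1$, and order the vertices so that $|\alpha_0|$ is maximal. Then $v_0=-\sum_{j\ge1}(\alpha_j/\alpha_0)v_j$, and $v_1,\dots,v_d$ is a basis. Use
\[
x=x_0+2\delta^{-1}\sum_{j\ge1}s_jv_j,\qquad\zeta_j=2\delta^{-1}v_j\cdot\xi,\qquad Q=\delta^{-1}(|\xi|^2-R^2).
\]
We have $\partial_{\zeta_j}Q=\theta_j-\theta_0\alpha_j/\alpha_0$. The quantity $\zeta_0=2\delta^{-1}v_0\cdot\xi$ is a combination of $\zeta_1,\dots,\zeta_d$ with coefficients bounded by $1$. Hence \eqref{hess}, with $w=1$, shows again that the Hessian of $Q$ is $O(c)$. Moreover $||\xi|^2-R^2|\le2$ on the spectra. So Proposition \ref{multi} applies with $n=d$ to $\phi(s)u^i(t,\cdot)$, $1\le i\le d$.

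The box $\{|s|\le1\}$ contains a ball about $x_0$ of radius $\gtrsim1$, by \eqref{width}. Thus the proof of \eqref{orth} applies, with $w=1$, to the spatial kernel $\kappa$ adapted to this box. Integrating in $x_0$ and $t$, we obtain
\[
\Big\|\prod_{i\ge1}|u^i|^{\frac2d}\Big\|_q\lesssim\prod_{i\ge1}\Big\|\sum_m\kappa*_x|u_m^i|^2\Big\|_q^{\frac1d}\le1 .\qedhere
\]
\end{proof}

\subsection{Sets of small mass}
In the next lemma $\K$ is fixed, but the supremum runs over all scales $w$.

\begin{lem}[Maximal estimate]\label{light}
Given $\ep>0$, $b\ge1$ and $0\le j\le d$, there is $\ep'>0$, independent of $N$ and $\K$, with the following property. Let $u$ be a wave of mass at most $1$, and let $\pi$ be the orthogonal projection onto a $j$-dimensional subspace $V\subset\R^d$. Call $(P,w)$ \emph{light} if $w\ge1$, $P\subset V$ is an intersection of at most $b$ closed half-spaces, and
\[
\mu_u\{m:\dist(\pi m,P)\le3jw\}\le\ep' .
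\]
Then
\[
\Big\|\sup_{(P,w)\ \mathrm{light}}\int_{\pi^{-1}P}h_w[u](\sigma)d\sigma\Big\|_q\le\ep D .
\]
\end{lem}

\begin{proof}
We use induction on $j$, and write $\mu=\mu_u$. If $j=0$ and some light $P$ is nonempty, then $u$ has mass at most $\ep'$, and \eqref{hus} suffices.

Let $j\ge1$. Apply Lemma \ref{cells} to $\pi_*\mu$ with a small $\gamma$, and take $\ep'\le\gamma$. For a cell $S$, write $u_S$ and $\mu(S)$ for the quantities associated with $\pi^{-1}S$. A cell meeting a light $P$ is contained in $P$ or meets one of its bounding hyperplanes. These cells therefore have total mass at most $(b+1)\gamma$.

\emph{1) Away from the hyperplanes.} If $\pi\sigma$ is at distance more than $w$ from every hyperplane of the family, then $h_w[u](\sigma)=h_w[u_S](\sigma)$, where $S\ni\pi\sigma$. By \eqref{hus} and H\"older's inequality, such $\sigma$ contribute at most a constant times
\[
\sum_{S\cap P\ne\emptyset}M|u_S|^2\le\big((b+1)\gamma\big)^{1-\frac1q}\Big(\sum_{\mu(S)>0}\mu(S)^{1-q}\big(M|u_S|^2\big)^q\Big)^{\frac1q}.
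\]
The last factor does not depend on $(P,w)$, and its $L^q$ norm is $O(D)$. Fix $\gamma$ so that this contribution has norm at most $\ep D/2$.

\emph{2) Near a hyperplane.} The number of hyperplanes is now bounded. It remains to bound, by an arbitrarily small multiple of $D$, the contribution of the $\sigma$ with $\dist(\pi\sigma,H)\le w$, for one fixed hyperplane $H$.

Let $\gamma_1>0$ and $\varrho(m)=\dist(\pi m,H)$. Choose $0=r_0<r_1<\dots<r_J=\infty$, with $J\le C(\gamma_1)$, such that $\mu\{r_l<\varrho<r_{l+1}\}\le\gamma_1$ for each $l$. Put $f_l=u_{\{\varrho\le r_l\}}$ and $g_l=u_{\{r_l<\varrho<r_{l+1}\}}$. If $r_l\le2w<r_{l+1}$, then for the $\sigma$ in question
\[
h_w[u](\sigma)\le2h_w[f_l](\sigma)+2h_w[g_l](\sigma).
\]
The terms $g_l$ contribute at most
\[
C\big\|\max_lM|g_l|^2\big\|_q\lesssim D\Big(\sum_l\mu_{g_l}(\R^d)^q\Big)^{\frac1q}\le\gamma_1^{1-\frac1q}D .
\]
Fix $\gamma_1$ small. It remains to treat each of the boundedly many $f_l$.

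Let $\pi'$ be the projection onto the $(j-1)$-dimensional subspace parallel to $H$, and let
\[
P'=\pi'\big(P\cap\{\dist(\cdot,H)\le w\}\big).
\]
This is a polyhedron with at most $C(b)$ faces, and it contains $\pi'\sigma$. If $m$ is a label of $f_l$ and $\dist(\pi'm,P')\le3(j-1)w$, then $\dist(\pi m,P)\le3jw$, because $\varrho(m)\le2w$. Hence $(P',w)$ is light for $f_l$ and $\pi'$. The induction hypothesis concludes once $\ep'$ is small enough.
\end{proof}

\section{Decoupling without loss: the proof of Theorem \ref{T1}}

Suppose that the nondecreasing function $D(N)$ tends to infinity. We call a nonnegative function \emph{negligible} if its $L^q$ norm is $o(D)$ as $N\to\infty$, uniformly over the waves and the geometric data involved. H\"older's inequality gives the following fact.
\begin{itemize}
\item[$(*)$] If finitely many nonnegative functions have $L^q$ norm $O(D)$ and their minimum is negligible, then so is their geometric mean with any fixed positive weights.
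\end{itemize}

\begin{prop}\label{ind}
For each $0\le k\le d$ there is $c_k>0$ such that $\min_i|u^i|^2$ is negligible for all $k$-frames of aperture $c_k$.
\end{prop}

Every wave of mass at most $1$ is a $0$-frame, with $v_0=0$, $w=N$ and $\delta=N/c_0$. So the case $k=0$ says that $D=o(D)$. This contradiction proves Theorem \ref{T1}.

The case $k=d$ is Lemma \ref{top}. In the rest of this section we fix $k<d$ and assume the proposition for $k+1$. We choose $A$ large in terms of $d$ and $c_{k+1}$, and then $c=c_k$ small in terms of $A$, $c_*$ and $c_{k+1}$. Implicit constants may depend on $A$.

Let $u^0,\dots,u^k$ be a $k$-frame of aperture $c$ and width $\delta$, with no $u^i$ equal to zero. Write $\mu_i=\mu_{u^i}$. The kernels $\kappa_w$ always refer to the body of this frame.

\subsection{Planes and separation}
For $\ell=(\ell_0,\dots,\ell_k)\in E^{k+1}$ put
\[
|\ell|=\max_j|\ell_j|,\qquad\nu_\ell(\xi)=\nu(\xi)-\sum_j\theta_j(\xi)\ell_j .
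\]
Then $\xi=\sum\theta_j(\xi)(v_j+\ell_j)+\nu_\ell(\xi)$, so $\{\nu_\ell=0\}$ is the $k$-plane through the points $v_j+\ell_j$.

Let $\mathbf m=(m_0,\dots,m_k)$, where $m_i$ is a label of $u^i$. By \eqref{lab}, the matrix $(\theta_j(m_i))$ is close to the identity. So there is a unique $\ell(\mathbf m)$ whose plane contains all the $m_i$, and
\begin{equation}\label{plane}
\tfrac12|\ell-\ell(\mathbf m)|\le\max_i|\nu_\ell(m_i)|\le2|\ell-\ell(\mathbf m)|\quad\mbox{for all }\ell .
\end{equation}
Let $\mathcal L$ be the finite set of all $\ell(\mathbf m)$. For $\ell\in\mathcal L$ we have $|\ell|\le2c\delta$. Consequently $\nu_\ell$ is $2$-Lipschitz, and $|\nu_\ell|\le4c\delta$ on all labels of the frame. The vertices $v_j+\ell_j$ satisfy \eqref{width} with the same $\delta$, and their body is comparable to $\K$.

\begin{lem}[Separation]\label{sep}
Let $\ell\in\mathcal L$ and $w\ge1$. Let $f^0,\dots,f^k,g$ be waves of mass $O(1)$. Assume that the labels of $f^i$ are labels of $u^i$ with $|\nu_\ell|\le w$, and that the labels of $g$ are labels of the frame with $|\nu_\ell|\ge Aw$. Then $\min(|f^0|^2,\dots,|f^k|^2,|g|^2)$ is negligible.
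\end{lem}

\begin{proof}
We may assume that all masses are at most $1$ and that $g\ne0$, so that $Aw\le4c\delta$. The $f^i$ form a $k$-frame with vertices $v_j+\ell_j$, aperture $2c$ and thickness $w$. Define $F,F^*$ for this frame as in Lemma \ref{local}.

Let $I$ be a cube of side $w$ containing a label $m$ of $g$, and put $y=\nu_\ell(m)$. Then $Aw\le|y|\le\delta$. We add $m$ as a new vertex. If $\sum a_j+a_*=0$ and $\tilde a=a+a_*\theta(m)$, then
\[
\xi:=\sum_ja_j(v_j+\ell_j)+a_*m=\sum_j\tilde a_j(v_j+\ell_j)+a_*y .
\]
The component of $\xi$ orthogonal to $E$ gives $\delta|\tilde a|_1\le|\xi|$. The component in $E$ then gives $|a_*||y|\le2|\xi|$. Hence $|a|_1+|a_*|\le7|\xi|/|y|$, and the enlarged simplex has width $|y|/7\ge Aw/7$.

For large $A$, the waves $f^0,\dots,f^k$ and $\mu_g(I)^{-1/2}g_I$ thus form a $(k+1)$-frame of aperture $c_{k+1}$ and thickness $\sqrt d\,w$. So do their averages by $\kappa_w$. By the induction hypothesis and $(*)$,
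\[
\int\big(\kappa_w*|g_I|^2\big)(F^*)^{q-1}\le\mu_g(I)\,o(D^q).
\]
Put $G^*=\kappa_w*|g|^2$. Summing over $I$ and using \eqref{orth}, we get $\int G^*(F^*)^{q-1}=o(D^q)$.

Define $\vartheta\in(0,1)$ by $q-\vartheta=(1-\vartheta)q_1$. We have $\min(F,|g|^2)^q\le|g|^{2\vartheta}F^{q-\vartheta}$. Average this over $z+w^{-1}\K$, use H\"older's inequality and \eqref{loc}, and integrate in $z$. The result is
\[
\int\min(F,|g|^2)^q\lesssim\int(G^*)^\vartheta(F^*)^{q-\vartheta}\le\Big(\int G^*(F^*)^{q-1}\Big)^\vartheta\|F^*\|_q^{q(1-\vartheta)}=o(D^q).\qedhere
\]
\end{proof}

\subsection{Decomposition of the set of planes}
Fix $\ep\in(0,1)$. All families constructed below have cardinality bounded in terms of $\ep$, independently of $N$ and of the frame. Implicit constants do not depend on $\ep$, but the rate in $o(\cdot)$ may.

Let $\ep'$ be given by Lemma \ref{light} for $j=d$ and $b=2d$. Let $\lambda$ be the image of $\mu_0\otimes\dots\otimes\mu_k$ under $\mathbf m\mapsto\ell(\mathbf m)$. By Lemma \ref{net}, there is a nonempty $X\subset\mathcal L$ of bounded cardinality such that
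\begin{equation}\label{netX}
\lambda(B)\le(\ep')^{k+1}\quad\mbox{for every ball }B\subset E^{k+1}\mbox{ disjoint from }X .
\end{equation}
Take $\gamma>0$ with $\gamma^{q-1}\#X\le\ep$. Choose boundedly many radii $1=r_0<r_1<\dots<r_J=4c\delta$ such that
\begin{equation}\label{neck}
\mu_i\{r_l<|\nu_\ell|<r_{l+1}\}\le\gamma\quad\mbox{for all }i,l\mbox{ and all }\ell\in X .
\end{equation}
Let $A_1=48A^2$. We divide the elements $\ell^*$ of $\mathcal L$ into three types, according to the value of $\varrho=\dist(\ell^*,X)\le r_J$:
\begin{enumerate}
\item[(a)] $\varrho\le A_1$;
\item[(b)] $A_1r_l<\varrho<r_{l+1}/A_1$ for some $l$;
\item[(c)] $\varrho>A_1$, and $r_l/A_1\le\varrho\le A_1r_l$ for some $l$.
\end{enumerate}

For $\ell$ of type (c) put $w_\ell=\dist(\ell,X)/(24A)\ge2A$. Let $Y$ be a maximal set of elements of type (c) such that $|\ell-\ell'|\ge\min(w_\ell,w_{\ell'})/(4A)$ for distinct $\ell,\ell'\in Y$. A volume count gives $\#Y\lesssim(J+1)\#X$. By maximality, for each $\ell^*$ of type (c) there is $\ell\in Y$ with
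\begin{equation}\label{cover}
|\ell^*-\ell|\le w_\ell/(4A).
\end{equation}

Fix $\chi\in C_c^\infty(E)$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $\ell\in Y$ define
\[
u^{i,\ell}=\mathrm{Op}\big(\chi(\nu_\ell(\xi)/w_\ell)\big)u^i .
\]
This multiplier is a superposition of spatial translations at scale $w_\ell^{-1}$, with a rapidly decreasing weight. Hence $u^{i,\ell}$ is a wave of mass $O(1)$, and
\begin{equation}\label{cut}
h_{w_\ell}[u^{i,\ell}](\sigma)\lesssim\mathbf 1_{\{|\nu_\ell(\sigma)|\le3w_\ell\}}\,h_{w_\ell}[u^i](\sigma).
\end{equation}
The labels of $u^{i,\ell}$ have $|\nu_\ell|\le3w_\ell$, and those of $u^i-u^{i,\ell}$ have $|\nu_\ell|\ge w_\ell/2$.

\begin{lem}\label{point}
We have $\min_i|u^i|\le3\max(T_a,T_b,T_c)+\mathcal E$, where $\mathcal E^2$ is negligible and
\begin{gather*}
T_a=\max_{\ell\in X}\min_i\big|u^i_{\{|\nu_\ell|\le2AA_1\}}\big|,\qquad
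T_b=\max_{\ell\in X}\max_{i,l}\big|u^i_{\{r_l<|\nu_\ell|<r_{l+1}\}}\big|,\\
T_c=\max_{\ell\in Y}\min_i|u^{i,\ell}| .
\end{gather*}
\end{lem}

\begin{proof}
Partition the labels of each $u^i$ into classes according to the signs, in $\{-,0,+\}$, of the numbers $|\nu_\ell(m)|-a$. Here either $\ell\in X$ and $a$ is one of $2A_1$, $2AA_1$, $r_l/A$, $r_l$, $Ar_l$, or $\ell\in Y$ and $a=w_\ell/(2A)$. The number of classes is at most some $K=K(\ep)$.

Consider the waves $u^i_S$, with $S$ a union of classes, and the waves $u^i-u^{i,\ell}$, $\ell\in Y$. Let $\mathcal E$ be $3K$ times the maximum of $\min(|f^0|,\dots,|f^k|,|g|)$ over all tuples of these waves which satisfy the hypotheses of Lemma \ref{sep} for some $\ell$ and $w$. There are boundedly many tuples, so $\mathcal E^2$ is negligible.

Fix a point $z$ at which $\Lambda:=\min_i|u^i|>\mathcal E$. All functions below are evaluated at $z$. In each of the above tuples, some member has modulus less than $\Lambda/(3K)$. Choose classes $S_i$ with $|u^i_{S_i}|\ge\Lambda/K$, choose $m_i\in S_i$, and put $\ell^*=\ell(\mathbf m)$.

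\emph{1) $\ell^*$ has type (a).} Let $\ell\in X$ be nearest to $\ell^*$. By \eqref{plane}, every $S_i$ lies in $\{|\nu_\ell|\le2A_1\}$. The choice $f^i=u^i_{S_i}$ shows that $|u^j_{\{|\nu_\ell|>2AA_1\}}|<\Lambda/3$ for every $j$. Thus $T_a\ge\Lambda/3$.

\emph{2) $\ell^*$ has type (b).} Let $\ell\in X$ be nearest to $\ell^*$. By \eqref{plane}, every $S_i$ lies in $\{|\nu_\ell|\le r_{l+1}/A\}$. As before,
\[
\big|u^j_{\{|\nu_\ell|\ge r_{l+1}\}}\big|<\Lambda/3\quad\mbox{for every }j .
\]
By \eqref{plane} again, some $S_i$ lies in $\{|\nu_\ell|>Ar_l\}$. Taking $g=u^i_{S_i}$ and $f^j=u^j_{\{|\nu_\ell|\le r_l\}}$, we find that
\[
\big|u^j_{\{|\nu_\ell|\le r_l\}}\big|<\Lambda/3\quad\mbox{for some }j .
\]
Thus $T_b\ge\Lambda/3$.

\emph{3) $\ell^*$ has type (c).} Take $\ell\in Y$ as in \eqref{cover}. Every $S_i$ lies in $\{|\nu_\ell|\le w_\ell/(2A)\}$. Hence $|u^j-u^{j,\ell}|<\Lambda/3$ for every $j$, and $T_c\ge\Lambda/3$.
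\end{proof}

\subsection{Proof of Proposition \ref{ind}}
We estimate the three terms of Lemma \ref{point}.

\emph{1) On $T_a$.} For each $\ell\in X$, the waves in $T_a$ form a frame of thickness $2AA_1$ and aperture $c_*$, because $\delta\ge1/c$. Lemma \ref{local} gives $\|T_a\|_p^p\lesssim\#X=o(D^q)$.

\emph{2) On $T_b$.} By \eqref{neck} and the definition of $D$,
\[
\|T_b\|_p^p\le D^q\sum_{\ell\in X}\sum_{i,l}\mu_i\{r_l<|\nu_\ell|<r_{l+1}\}^q\lesssim\gamma^{q-1}\#X\,D^q\le\ep D^q .
\]

\emph{3) On $T_c$.} For $\ell\in Y$, the waves $u^{i,\ell}$ form, after division by a constant, a frame of aperture $2c$ and thickness $3w_\ell$. By Lemma \ref{local},
\[
\|T_c\|_p^p\lesssim\sum_{\ell\in Y}\int F_\ell^q,\qquad F_\ell=\prod_i\big(\kappa_{w_\ell}*|u^{i,\ell}|^2\big)^{\frac1{k+1}} .
\]

We first replace the sum by a maximum. Call $\ell,\ell'\in Y$ neighbors if $|\ell-\ell'|\le12A\max(w_\ell,w_{\ell'})$. For neighbors, $w_\ell$ and $w_{\ell'}$ differ by a factor of at most $2$. So each $\ell$ has $O(1)$ neighbors.

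Suppose that $\ell,\ell'$ are not neighbors and $w_\ell\le w_{\ell'}$. Choose $j$ with $|\ell_j-\ell_j'|=|\ell-\ell'|$. By \eqref{lab}, the labels of $u^{j,\ell'}$ satisfy
\[
|\nu_\ell|\ge\tfrac12|\ell-\ell'|-3w_{\ell'}\ge3Aw_\ell .
\]
Apply Lemma \ref{sep}, with $w=3w_\ell$, to the averages of $u^{0,\ell},\dots,u^{k,\ell}$ by $\kappa_{w_\ell}$ and the average of $u^{j,\ell'}$ by $\kappa_{w_{\ell'}}$. By $(*)$, the function $\min(F_\ell,F_{\ell'})\le(F_\ell F_{\ell'})^{1/2}$ is negligible. Consequently
\[
\sum_{\ell\in Y}\int F_\ell^q\lesssim\int\max_{\ell\in Y}F_\ell^q+o(D^q).
\]

It remains to bound the maximum. Let $P_\ell$ be the set where all coordinates of $\nu_\ell$, in an orthonormal basis of $E$, have modulus at most $3w_\ell$. Points within $3dw_\ell$ of $P_\ell$ have $|\nu_\ell|\le9dw_\ell$. If all the $m_i$ are such points, then \eqref{plane} gives
\[
|\ell(\mathbf m)-\ell|\le18dw_\ell<\dist(\ell,X).
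\]
By \eqref{netX}, $\prod_i\mu_i\{|\nu_\ell|\le9dw_\ell\}\le(\ep')^{k+1}$. So $(P_\ell,w_\ell)$ is light for at least one of the waves $u^i$. Let $G_i$ be the supremum in Lemma \ref{light} for $u^i$, so that $\|G_i\|_q\le\ep D$. By \eqref{hus} and \eqref{cut},
\[
\max_{\ell\in Y}F_\ell\lesssim\Big(\sum_iG_i\Big)^{\frac1{k+1}}\Big(\sum_iM|u^i|^2\Big)^{\frac k{k+1}} .
\]
The right side has $L^q$ norm $O(\ep^{\frac1{k+1}}D)$.

Collecting the three estimates, we have
\[
\big\|\min_i|u^i|^2\big\|_q^q\le C\big(\ep+\ep^{\frac q{k+1}}\big)D^q+o(D^q),
\]
with $C$ independent of $\ep$. Let $N\to\infty$ and then $\ep\to0$. This proves Proposition \ref{ind}, and hence Theorem \ref{T1}.\qed

\section{Rough potentials: the proof of Theorems \ref{T2} and \ref{T3}}

\subsection{Estimates for the free equation}
After a dilation, the frequencies of the flat torus form a $1$-separated lattice $\Gamma$. Each $n\in\Gamma$ is within $\frac1{2\sqrt d}<\frac12$ of a point $m\in d^{-1}\Z^d$, and these points are distinct. Let $f=\sum a_ne^{in\cdot x}$ be a finite sum. Take a Schwartz function $\phi$ with spectrum in $[-\frac14,\frac14]$ and $|\phi|\ge1$ on $[0,1]$, and a nonzero Schwartz function $\psi$ on $\R^d$ with compact spectrum. For large $L$, Theorem \ref{T1}(i) applies to
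\[
u_m=a_n\phi(t)\psi(x/L)e^{i(n\cdot x-|n|^2t)} .
\]
Dividing \eqref{dec} by $L^{d/p}$ and letting $L\to\infty$ gives \eqref{str}. If all the $n$ satisfy $||n|^2-R^2|\le\frac12$, replace $e^{-i|n|^2t}$ by $e^{-iR^2t}$ and use Theorem \ref{T1}(ii). This gives \eqref{eig}. The dilation changes the time interval and the spectral window by fixed factors, so Theorem \ref{T2} follows.\qed

\subsection{Global well-posedness in $L^2(\T^d)$}
We may assume $r<\infty$. Put $p=\frac{2r}{r-1}$ and take $p<p_1<\frac{2d}{d-1}$. Let $\tau\in\R$ and $K\ge1$. By Theorem \ref{T2}, the projection onto the frequencies with $|\tau+|n|^2|\le K$ has norm $O(K^{1/2})$ from $L^2$ to $L^{p_1}$. By interpolation, it has norm $O(K^{b_0})$ from $L^2$ to $L^p$, for some $b_0<\frac12$. Summing over dyadic $K$, we get for $b_0<b<\frac12$
\begin{equation}\label{res}
\|f\|_{L^p(\T^d)}\lesssim\|\langle\tau-\Delta\rangle^bf\|_{L^2(\T^d)},\quad\mbox{uniformly in }\tau .
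\end{equation}
Let $\|u\|_{X^b}=\|\langle\tau+|n|^2\rangle^b\widehat u\|_{L^2_\tau\ell^2_n}$. Plancherel's theorem in time, H\"older's inequality in space and \eqref{res} give
\[
\|\eta u\|_{X^{-b}}\lesssim\|\eta\|_{L^r}\|u\|_{X^b}.
\]
Fix $\frac12<b_1<1-b$ and a cutoff $\psi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For $T\le1$ we have the standard estimate \cite{GTV}
\[
\Big\|\psi(t/T)\int_0^te^{i(t-t')\Delta}F(t')dt'\Big\|_{X^{b_1}}\lesssim T^{1-b-b_1}\|F\|_{X^{-b}} .
\]
So the Duhamel map is a contraction on $X^{b_1}$ for a time $T$ depending only on $\|\eta\|_{L^r}$. Iteration gives a strongly continuous group $U_\eta(t)$ on $L^2$, with solutions unique in $X^{b_1}$ locally in time.

Since $b_1>\frac12$, estimate \eqref{str} transfers to $X^{b_1}$. We record the consequence: for every bounded interval $I$ and $2\le p_2<\frac{2(d+1)}d$,
\begin{equation}\label{cont}
U_\eta:L^2(\T^d)\to L^{p_2}(I\times\T^d)\quad\mbox{is bounded and norm continuous in }\eta\in L^r .
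\end{equation}

\subsection{Global well-posedness in $H^2(\T^d)$}
As $r>d\ge2$, we have $\|\eta f\|_2\lesssim\|\eta\|_r\|f\|_{H^1}$. So $\lambda-\Delta-\eta$ is an isomorphism from $H^2$ to $L^2$ for large $\lambda$, and its inverse is norm continuous in $\eta\in L^r$. This inverse commutes with $U_\eta(t)$ when $\eta$ is smooth, and hence for every $\eta\in L^r$. Thus $U_\eta$ is a strongly continuous group on $H^2$. Interpolation gives the range $0\le s\le2$.

\subsection{Ill-posedness above $H^2(\T^d)$}
Let $\eta=\sum_{j\ge1}j^{-2}\cos(2^jx_1)$. It is bounded and belongs to no Sobolev space of positive order. Suppose that \eqref{eq} is well-posed in $H^s$ with $s>2$. For large $\lambda$, the function
\[
v=\lambda\int_0^\infty e^{-\lambda t}U_\eta(t)1\,dt
\]
belongs to $H^s$ and solves $v=1-(i\lambda+\Delta)^{-1}(\eta v)$. This resolvent has norm $O(\lambda^{-1})$ on $L^2$ and on $L^\infty$, and it maps $L^\infty$ to $W^{1,\infty}$. So $v$ is Lipschitz and $|v-1|\le\frac12$. The equation gives $\eta v\in H^{s-2}$. Hence $\eta\in H^{\min(s-2,1)}$, a contradiction. Theorem \ref{T3} is proved.\qed

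\section{Observability: the proof of Theorem \ref{T4}}

The reduction of observability to integrability is due to Burq and Zhu \cite{BZhu}, and the induction on resonant subgroups goes back to \cite{AM}. We give a short version suited to \eqref{cont}.

An operator on $\ell^2(\Z^j)$ is \emph{band-dominated} if it is a norm limit of bounded operators with finitely many nonzero diagonals. Its \emph{limit operators} are the strong limits of its conjugates by sequences of translations tending to infinity. We use the theorem of Lindner and Seidel \cite{LS}: a band-dominated operator is Fredholm if all its limit operators are invertible.

Assume $r<\infty$. Let $\chi\ge0$ be a bounded function on $\R\times\T^d$ with compact support and $\int\chi>0$. Define the nonnegative operator $G[\eta,\chi]$ by
\[
\langle G[\eta,\chi]f,f\rangle=\iint\chi|U_\eta(t)f|^2dtdx .
\]
It suffices to prove that $G[\eta,\chi]$ is invertible. By \eqref{cont}, it is norm continuous in $(\eta,\chi)\in L^r\times L^{d+2}$, for $\chi$ supported in a fixed time interval. If $\eta$ and $\chi$ are trigonometric polynomials in $x$, the Dyson series shows that it is band-dominated on $\ell^2(\Z^d)$. By continuity this is true in general.

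Suppose that the spatial Fourier coefficients of $\eta$ and $\chi$ are supported in a subgroup $\Gamma\subset\Z^d$. We prove invertibility by induction on the rank of $\Gamma$. In rank $0$, $G=G[\eta,\chi]$ is a positive multiple of the identity. In general, $G$ and $U_\eta$ preserve $\ell^2(n+\Gamma)$ for every $n$. If two cosets differ by an integer vector orthogonal to $\Gamma$, the restrictions of $G$ are unitarily equivalent. This leaves finitely many cosets, so we may work on one of them.

\emph{1) $G$ is Fredholm.} Let $n_j\in\Gamma$ tend to infinity. After passing to a subsequence, for each $h\in\Gamma$ the integer $h\cdot n_j$ is constant or tends to infinity in modulus. The $h$ of the first kind form a subgroup $\Gamma'$ of smaller rank. Replacing $n_j$ by $n_j-n_1$, which conjugates the limit operator by a translation, we may assume $n_j\perp\Gamma'$.

By Galilean invariance, $e^{-in_j\cdot x}Ge^{in_j\cdot x}$ is the operator associated with the potential $\eta(x+2tn_j)$ and the weight $\chi(t,x+2tn_j)$. Let $\eta',\chi'$ be obtained by keeping only the Fourier coefficients in $\Gamma'$. They are averages of spatial translates of $\eta,\chi$, so they satisfy the same hypotheses. The matrix entries of the conjugated operator converge to those of $G[\eta',\chi']$. For trigonometric polynomials this follows from the Dyson series and the Riemann--Lebesgue lemma, and in general from norm continuity. By the induction hypothesis every limit operator is invertible. Hence $G$ is Fredholm.

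\emph{2) $G$ is injective.} Let $K=\dim\ker G$ and $f\in\ker G$. Then $u=U_\eta f$ vanishes on $\{\chi>0\}$. For small $s$, the weight
\[
\chi_s(t,x)=\chi(t,x)\prod_{j=1}^K\mathbf 1_{\{\chi(t+js,x)>0\}}
\]
has spatial spectrum in $\Gamma$ and is close to $\chi$ in $L^{d+2}$. Thus $\dim\ker G[\eta,\chi_s]\le K$ on our coset. This kernel contains $U_\eta(js)f$ for $0\le j\le K$. So, for each small $s$, a nonzero polynomial of degree at most $K$ in $U_\eta(s)$ annihilates $f$. By the spectral theorem, $f$ is a finite sum of eigenfunctions of $-\Delta-\eta$ with distinct eigenvalues.

Now $u(t,x)$ is analytic in $t$. By Fubini's theorem, each of these eigenfunctions vanishes on a set of positive measure. Such an eigenfunction has a zero of infinite order \cite{FG}, and then vanishes identically by strong unique continuation \cite{JK}. Both results hold for potentials in $L^{d/2}_{\mathrm{loc}}$ when $d\ge3$; when $d=2$ we add a dummy variable. Hence $f=0$.

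A self-adjoint, injective Fredholm operator is invertible. This closes the induction. Taking $\Gamma=\Z^d$, and $\chi$ the indicator of a bounded subset of $\Omega$ of positive measure, proves Theorem \ref{T4}.\qed

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman and F. Maci\`a, Semiclassical measures for the Schr\"odinger equation on the torus, J. Eur. Math. Soc. 16 (2014).

\bibitem{BLW1} R. Bai, Y. Lian and Y. Wu, Regularization for the Schr\"odinger equation with rough potential: one-dimensional case, arXiv:2510.25540.

\bibitem{BLW2} R. Bai, Y. Lian and Y. Wu, Regularization for the Schr\"odinger equation with rough potential: high-dimensional case, arXiv:2510.25555.

\bibitem{BB} J. Bennett and N. Bez, Closure properties of solutions to heat inequalities, J. Geom. Anal. 19 (2009).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006).

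\bibitem{B93a} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).

\bibitem{B93b} J. Bourgain, Eigenfunction bounds for the Laplacian on the $n$-torus, Internat. Math. Res. Notices (1993).

\bibitem{B13} J. Bourgain, Moment inequalities for trigonometric polynomials with spectrum in curved hypersurfaces, Israel J. Math. 193 (2013).

\bibitem{BBZ} J. Bourgain, N. Burq and M. Zworski, Control for Schr\"odinger operators on 2-tori: rough potentials, J. Eur. Math. Soc. 15 (2013).

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $\ell^2$ decoupling conjecture, Ann. of Math. 182 (2015).

\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).

\bibitem{BZhu} N. Burq and H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, preprint (2025).

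\bibitem{BZ} N. Burq and M. Zworski, Rough controls for Schr\"odinger operators on 2-tori, Ann. H. Lebesgue 2 (2019).

\bibitem{FG} D. G. de Figueiredo and J.-P. Gossez, Strict monotonicity of eigenvalues and unique continuation, Comm. Partial Differential Equations 17 (1992).

\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997).

\bibitem{G} L. Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015).

\bibitem{HW} D. Haussler and E. Welzl, $\varepsilon$-nets and simplex range queries, Discrete Comput. Geom. 2 (1987).

\bibitem{HK} S. Herr and B. Kwak, Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$, Forum Math. Pi 12 (2024).

\bibitem{JK} D. Jerison and C. E. Kenig, Unique continuation and absence of positive eigenvalues for Schr\"odinger operators, Ann. of Math. 121 (1985).

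\bibitem{KV} R. Killip and M. Visan, Scale invariant Strichartz estimates on tori and applications, Math. Res. Lett. 23 (2016).

\bibitem{LS} M. Lindner and M. Seidel, An affirmative answer to a core issue on limit operators, J. Funct. Anal. 267 (2014).

\bibitem{Ma} J. Matou\v sek, Efficient partition trees, Discrete Comput. Geom. 8 (1992).

\bibitem{MWZ} N. J. Mauser, Y. Wu and X. Zhao, The cubic nonlinear Schr\"odinger equation with rough potential, preprint (2024).

\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{Z} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
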